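\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ms}{\mathscr}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vsp}{\vspace{3mm}}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}
\title[Anti-self-dual metrics with prescribed scalar curvature]{Anti-self-dual metrics with prescribed scalar curvature on blown-up four-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a metric on a compact oriented four-orbifold, and let $f$ be a function such that $W^++s/12>f/12$ on self-dual 2-forms. We prove that $g$ is a limit of anti-self-dual metrics with scalar curvature $f$ on the connected sums with many copies of $\CPb$. The coefficient of $s$ is optimal. Consequently, up to such connected sums, the existence of anti-self-dual metrics of positive scalar curvature, and of scalar-flat anti-self-dual ALE metrics, is equivalent to an open curvature inequality. The argument includes a short new proof of Taubes' existence theorem.
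\end{abstract}
\maketitle

\section{Introduction}
The metrics of negative mass on $\ms O(-n)$ found by C.\,LeBrun \cite{LB88} are basic examples of asymptotically locally Euclidean (ALE) metrics which are scalar-flat and anti-self-dual (ASD). Adding a point at infinity turns such a metric into an ASD structure on a compact orbifold. This structure is of \emph{positive type}, meaning that it contains a metric of positive scalar curvature, and the Green function of the conformal Laplacian reverses the process. The deformations of LeBrun's orbifold were studied by J.\,Viaclovsky \cite{V13} and N.\,Honda \cite{Hon13}. For $n>3$ they form a moduli space of dimension $4n-12$ at generic points.

Behind these works lies the problem of deciding which spaces carry ASD structures of positive type, and what such structures can look like. The constructions known to us are either explicit \cite{LB91,J95,CS04}, or they deform or glue spaces which are ASD already \cite{DF89,Fl91,KS01,LM08,Ka11}. On the other hand, C.\,H.\,Taubes \cite{T92} started from an arbitrary compact oriented 4-manifold $M$, and proved that $M\#N\CPb$ has an ASD metric when $N$ is large. His theorem says nothing about the scalar curvature. Some hypothesis is needed to control its sign, since positive type forces $b^+=0$ \cite{LB86}. In this paper we find the hypothesis.

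It concerns the block of the curvature operator acting on self-dual 2-forms,
\[
A(g)=W^++\frac{s}{12}.
\]
Thus $g$ is ASD with scalar curvature $f$ exactly when $A(g)=f/12$. In Section \ref{s:constr} we show that this equation can be solved, after blowing up, whenever the corresponding strict inequality can:

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a compact connected oriented Riemannian $4$-orbifold, and let $f$ be a smooth function on $M$ such that
\begin{equation}\label{hyp}
A(g)-\frac{f}{12}\quad\text{is positive definite on $\Lambda^+$ at every point.}
\end{equation}
Let $\eta>0$. Then for every sufficiently large $N$ there are a smooth metric $\tilde g$ on $\tilde M=M\#N\CPb$ and a smooth map $\mu:\tilde M\to M$, which contracts $N$ disjoint spheres to non-singular points and is a diffeomorphism elsewhere, with the following properties.
\begin{enumerate}
\item[\em (i)] $\tilde g$ is ASD, and its scalar curvature is $f\circ\mu$.
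\item[\em (ii)] $\tilde g$ is unobstructed.
\item[\em (iii)] We have $\tilde g\ge(1-\eta)\mu^*g$ everywhere, and $\tilde g\le(1+\eta)\mu^*g$ outside a set of $\tilde g$-volume less than $\eta$. Moreover $\mu$ changes all distances by less than $\eta$.
\end{enumerate}
\end{theorem}
\noindent
Here \emph{unobstructed} means that the linearization of $W^+$ is surjective. The singular set of $M$ may be empty, and it need not consist of isolated points.

A sufficiently negative constant $f$ always satisfies \eqref{hyp}. So the theorem contains that of Taubes, which is not used in the proof. It also shows that every compact oriented Riemannian 4-manifold is a Gromov--Hausdorff limit of ASD manifolds of constant scalar curvature. The main case, however, is $A(g)>0$, where $f$ can be zero or positive. In Section \ref{s:pos} we deduce the following two criteria.

\begin{theorem}\label{thm:crit}
For a compact connected oriented $4$-orbifold $M$, the following are equivalent.
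\begin{enumerate}
\item[\em (i)] For some $N\ge0$, $M\#N\CPb$ has a metric with $A>0$.
\item[\em (ii)] For some $N\ge0$, $M\#N\CPb$ has an ASD structure of positive type.
\item[\em (iii)] For all sufficiently large $N$, every real number is the constant scalar curvature of an unobstructed ASD metric on $M\#N\CPb$.
\end{enumerate}
The equivalence fails if the condition in {\em (i)} is replaced by $A\ge0$, or by $W^++cs>0$ with any constant $c>1/12$.
\end{theorem}

\begin{theorem}\label{thm:ALE}
Let $M$ be as above, and suppose that $X=M\backslash\{\infty\}$ is a manifold for some point $\infty\in M$. If $M\#N_1\CPb$ has a metric with $A>0$ for some $N_1\ge0$, then $X\#N\CPb$ has a scalar-flat ASD ALE metric for all sufficiently large $N$. Conversely, if $X\#N\CPb$ has a scalar-flat ASD ALE metric with conformal compactification $M\#N\CPb$, then the latter has a metric with $A>0$.
\end{theorem}

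The condition $A>0$ is open in the $C^2$-topology, and it places no restriction on $W^-$ or on the trace-free Ricci tensor. For instance, take a representative of LeBrun's conformal class with positive scalar curvature. Every metric sufficiently close to it is a limit of ASD metrics of positive type on blow-ups, although the ASD structures on the orbifold itself have only finitely many moduli. Similarly, every hypersurface in $\RR^5$ which is compact and has positive principal curvatures is a limit of scalar-flat ASD metrics on $N\CPb$. The condition $A>0$ is stronger than the half-PIC condition of \cite{RS16}. Like the latter, it is preserved by the Ricci flow, as one sees from Hamilton's evolution equation for $A$ \cite{Ham86}.

The idea of cancelling $W^+$ by many small copies of $\CPb$ is due to Taubes. We add two observations, both explained in Section \ref{s:Burns}. First, the difference between the Burns metric and the flat metric is a fundamental solution for the linearization of the whole operator $A$. A blow-up in the direction of a complex structure $J$ therefore lowers $A$, on average, by a positive multiple of the projection onto the K\"ahler form of $J$. The sums of such projections fill the cone of positive definite endomorphisms, and this is the origin of \eqref{hyp}. Second, if the sizes of the blow-ups are treated as unknowns, the linearized operator has an approximate right inverse which is local. No global cokernel appears.

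There are other precedents. In the K\"ahler case, where $A$ has rank at most one, Kim, LeBrun and Pontecorvo \cite{KLP97} proved that every ruled surface has a blow-up with a scalar-flat K\"ahler metric. Our treatment of a single blow-up by weighted spaces is the usual one, as in \cite{KS01,AP06}. Theorem \ref{thm:main} is also analogous to Lohkamp's theorem that scalar curvature can be lowered by $C^0$-small deformations \cite{Lo99}. The averaged effect of many small perturbations is familiar from homogenization \cite{CM82}.

\vsp
\noindent{\bf Notation.}
We write $\Delta=\sum\nabla_j\nabla_j$. We fix $\alpha\in(0,1)$ and a smooth function $\chi:\RR\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. On compact spaces, $C^{k,\alpha}$ means the completion of the smooth sections in the H\"older norm. The \emph{$C^{k,\alpha}$-norm at scale $\rho$} of a tensor $u$ is $\sum_{j\le k}\rho^j\sup|\nabla^ju|+\rho^{k+\alpha}[\nabla^ku]_\alpha$, taken over a ball of radius comparable to $\rho$.

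\section{The Burns metric as a fundamental solution}\label{s:Burns}
\subsection{The operator $A$}
For a metric $g$, let $\Pi_g\in\operatorname{End}\Lambda^2$ be the orthogonal projection onto $\Lambda^+_g$. Let $S_g\subset\operatorname{End}\Lambda^2$ be the rank 6 bundle of symmetric endomorphisms of $\Lambda^+_g$, extended by zero on $\Lambda^-_g$. Then $A(g)$ is a section of $S_g$ with trace $s/4$, and $A(cg)=c^{-1}A(g)$ for constants $c>0$.

For $T\in\operatorname{End}\Lambda^2$, let $[T]_g\in S_g$ be the symmetric part of $\Pi_gT\Pi_g$. If $g'$ is close to $g$, then
\[
|[T]_g-T|\le C|g-g'|\,|T|\qquad(T\in S_{g'}).
\]
In particular the bracket maps $S_{g'}$ isomorphically onto $S_g$.

We write $A'_g$ for the linearization of $A$ at $g$, with values in $\operatorname{End}\Lambda^2$. If $A(g)=0$, it takes values in $S_g$. In coordinates, $A(g)$ has the form $F_1(g)\,\partial^2g+F_2(g)\,\partial g\,\partial g$, with universal smooth coefficients. Hence, on a ball of radius $\rho$, for metrics which are uniformly positive and bounded in $C^{2,\alpha}$ at scale $\rho$, we have
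\begin{equation}\label{basic}
\begin{gathered}
|A'_gu|\le C\rho^{-2}|u|,\qquad |A'_gu-A'_{g'}u|\le C\rho^{-2}|g-g'|\,|u|,\\
|A(g)-A(g')|\le C\rho^{-2}|g-g'|,\\
|A(g+u)-A(g)-A'_gu|\le C\rho^{-2}|u|^2 .
\end{gathered}
\end{equation}
The norms here are $C^{0,\alpha}$ on the left and $C^{2,\alpha}$ on the right, both at scale $\rho$.

If $J$ is an orthogonal complex structure compatible with the orientation, let $e_J\in S_g$ be the orthogonal projection onto the line spanned by its 2-form. When $(g,J)$ is K\"ahler, $W^+$ has eigenvalues $s/6,-s/12,-s/12$, and
\begin{equation}\label{Kahler}
A(g)=\frac s4\,e_J .
\end{equation}

\subsection{The fundamental solution}
Let $E$ be the Euclidean metric on $\RR^4$, and $r=|x|$. For a constant $J$ as above, put
\[
G_J=\frac{1}{\pi^2r^4}\left(r^2E-\langle x,dx\rangle^2-\langle Jx,dx\rangle^2\right).
\]
The $(1,1)$-form of $\pi^2G_J$ is $\frac i2\partial\bar\partial\log r^2$. So $G_J$ is the pull-back of a round metric on $\CP^1$, and it extends smoothly to the blow-up of $(\RR^4,J)$ at the origin. For each $a>0$, the tensor $E+aG_J$ on this blow-up is a \emph{Burns metric} \cite{LB88}. It is K\"ahler and scalar-flat. Using \eqref{Kahler} and differentiating in $a$, we get
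\begin{equation}\label{exact}
A(E+aG_J)=0,\qquad A'_{E+aG_J}\,G_J=0.
\end{equation}

\begin{proposition}\label{prop:fund}
There is a linear map $Q\mapsto G(Q)$, from $S_E$ to symmetric tensors whose coefficients are homogeneous of degree $-2$, such that $G(e_J)=G_J$ for every $J$ and
\[
A'_E\,G(Q)=Q\,\delta_0
\]
as distributions on $\RR^4$.
\end{proposition}

\begin{proof}
Let $J_1,J_2,J_3$ be a quaternionic triple, and put $\sigma_j=r^{-2}\langle J_jx,dx\rangle$. Using the corresponding basis of $\Lambda^+$, define
\[
G(Q)=\pi^{-2}\sum_{j,l}\big((\tr Q)\,\delta_{jl}-Q_{jl}\big)\,\sigma_j\sigma_l .
\]
If $J=\sum y_jJ_j$, then $e_J$ has matrix $(y_jy_l)$. Since $x,J_1x,J_2x,J_3x$ are orthogonal and of length $r$, we obtain $G(e_J)=G_J$.

For a smooth function $\phi$, let $u_\phi$ be the symmetric tensor with $(1,1)$-form $\frac i2\partial\bar\partial\phi$. The K\"ahler metric $E+tu_\phi$ has Ricci form $-i\partial\bar\partial\log(1+\frac t4\Delta\phi+O(t^2))$. So its scalar curvature is $-\frac t4\Delta^2\phi+O(t^2)$, and \eqref{Kahler} gives
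\begin{equation}\label{bilap}
A'_Eu_\phi=-\tfrac1{16}(\Delta^2\phi)\,e_J.
\end{equation}
This is an identity between operators with constant coefficients, so it holds for distributions. For $\phi=\log r^2$ we have $u_\phi=\pi^2G_J$, $\Delta\phi=4r^{-2}$ and $\Delta^2\phi=-16\pi^2\delta_0$. Thus $A'_EG_J=e_J\delta_0$. The $e_J$ span $S_E$, and the proposition follows.
\end{proof}

Formula \eqref{bilap} also shows that the principal symbol of $A'_g$ is surjective onto $S_g$ at every non-zero covector.

For $K\ge1$, put $G^K=\chi(r/K)\,G$ and $G_J^K=G^K(e_J)$. The next lemma says that a source can be exchanged for a few Burns terms, at the cost of a very small error.

\begin{lemma}\label{lem:cell}
Let $F:\RR^4\to S_E$ be smooth and supported in $\{r\le L\}$. Let $p_1,\dots,p_\ell$ be points of this ball, and suppose that $\sum c_me_{J_m}=\int F\,dx$ for some real numbers $c_m$ and complex structures $J_m$. Put
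\[
U=G^K*F-\sum_mc_m\,G^K_{J_m}(\,\cdot-p_m).
\]
Then $A'_EU=F+Z$ away from the $p_m$, where $Z$ is smooth on $\RR^4$. Both $U$ and $Z$ are supported in $\{r\le2K+L\}$, and
\[
|Z|+|\partial Z|\le C(L)\,K^{-5}\Big(\|F\|_{L^1}+\sum|c_m|\Big).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:fund} and homogeneity, $A'_EG^K=\delta_0-\Psi^K$. Here $\Psi^K(x)=K^{-4}\Psi^1(x/K)$, and $\Psi^1$ is a smooth $\operatorname{End}S_E$-valued function supported in $\{r\le2\}$. Hence $Z=-\Psi^K*\lambda$, where
\[
\lambda=F\,dx-\sum c_me_{J_m}\delta_{p_m}.
\]
The measure $\lambda$ has total integral zero. So in the convolution we may replace $\Psi^K(x-y)$ by $\Psi^K(x-y)-\Psi^K(x)$. For $|y|\le L$, this difference and its first derivatives in $x$ are bounded by $CLK^{-5}$.
\end{proof}

\subsection{The linearized equation on the Burns space}
We use one known fact about ASD metrics: the Fubini--Study metric on $\CPb$ is unobstructed \cite{DF89,Fl91}. Equivalently, $H^2(\Theta)=0$ on its twistor space, the flag manifold.

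\begin{proposition}\label{prop:inner}
Let $B=E+aG_J$, with $a$ in a fixed compact subset of $(0,\infty)$, and let $R\ge1$. There is a linear map $F\mapsto u$, defined on smooth sections of $S_B$ supported in $\{r\le R\}$, such that $u$ is smooth and $A'_Bu=F$. At each point, the $C^{2,\alpha}$-norm of $u$ at scale $\varrho=(1+r^2)^{1/2}$ is at most $C(R)\,\varrho^{-1}\|F\|_{C^{0,\alpha}}$.
\end{proposition}

\begin{proof}
After a dilation we may assume $a=\pi^2$. Then $g_1=\varrho^{-4}B$ extends to the Fubini--Study metric on $\CPb$. Indeed, with $r=\cot t$ and $J=J_3$, it is
\[
dt^2+\sin^2t\,(\sigma_1^2+\sigma_2^2)+\sin^2t\cos^2t\,\sigma_3^2 .
\]
The added point $\infty$ is $t=0$.

Let $D$ be the linearization of $W^+$ at $g_1$. By unobstructedness, the elliptic operator $DD^*$ is invertible. Let $F^\circ$ be the trace-free part of $F$, and put $v=D^*(DD^*)^{-1}(\varrho^4F^\circ)$. The $C^{2,\alpha}$-norm of $v$ is bounded by $C(R)\|F\|_{C^{0,\alpha}}$. So is its $C^3$-norm near $\infty$, because $F$ vanishes there.

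Lie derivatives of $g_1$ lie in the kernel of $D$, and they take every value at $\infty$. Subtracting one of them, chosen linearly in $v(\infty)$, we arrange $v(\infty)=0$. Then the $C^{2,\alpha}$-norm of $v$ at scale $t$ is $O(t)$. By conformal invariance, $u_0=\varrho^4v$ satisfies the required estimate, and the trace-free part of $A'_Bu_0$ is $F^\circ$.

It remains to correct the trace. For a function $\phi$ we have $A'_B(\phi B)=-\frac14(\Delta\phi)\Pi_B$. The function $\tr(F-A'_Bu_0)$ lies in the weighted space $C^{0,\alpha}_{-3}$. On an asymptotically flat 4-manifold, $\Delta:C^{2,\alpha}_{-1}\to C^{0,\alpha}_{-3}$ is an isomorphism \cite[\S9]{LP87}. So we can solve $-\frac34\Delta\phi=\tr(F-A'_Bu_0)$ and put $u=u_0+\phi B$.
\end{proof}

\section{Construction of the metrics}\label{s:constr}
Let $(M,g)$ and $f$ be as in Theorem \ref{thm:main}, and put
\[
P=A(g)-\frac f{12}\Pi_g .
\]
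This is positive definite on $\Lambda^+$. We work with the large metric $g_\eps=\eps^{-2}g$, which has $A(g_\eps)=\eps^2A(g)$. Lengths in $M$ are measured with $g_\eps$.

Three large parameters $K,R,K_0$ will be chosen, in this order, and $\eps$ is chosen last. A constant $C$ depends only on $(M,g,f)$, unless other dependence is displayed. A constant $C_*$ may also depend on $K,R,K_0$. The symbol $o(1)$ denotes a quantity which tends to zero with $\eps$ when these three are fixed.

\subsection{The blow-up and the function spaces}
Choose a maximal $1$-separated subset $\{x_\nu\}$ of the set of points at distance at least $L_0$ from the singular set. We call the $x_\nu$ \emph{sites}. If $M$ is a manifold, this is just a maximal $1$-separated subset of $M$.

In the orbifold case, use finitely many uniformizing charts on which the local groups act linearly. An element $\gamma\ne1$ fixes a proper subspace, and it moves a point by at least a fixed multiple of the distance to that subspace. Hence we can fix $L_0\ge1$, independently of $\eps$, so that all lifts of sites to a chart are again $1$-separated. Every point then lies within a bounded distance of a site.

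Each construction below takes place within a bounded distance of a site, and so inside a chart when $\eps$ is small. In a chart, sums over sites are understood to run over all their lifts. Choices are made once for each site in $M$, and are transported to its lifts by the local group. The resulting tensors are then invariant, and they agree on overlaps. With this convention we may argue as if $M$ were a manifold.

Fix oriented normal coordinates at each $x_\nu$, with Euclidean metric $E_\nu$. On any ball of fixed radius in these coordinates, $g_\eps=E_\nu+O(\eps^2)$ with all derivatives. For a fixed $L\ge 1$, there is a partition of unity $\{\varphi_\nu\}$ with uniformly bounded derivatives, such that $\varphi_\nu$ is supported in $\{|x|\le L\}$ and $\int\varphi_\nu\,dx\ge C^{-1}$. A ball of radius $t\ge1$ in a chart contains at most $Ct^4$ sites.

The number $n_\eps$ of sites satisfies $c_1\eps^{-4}\le n_\eps\le c_2\eps^{-4}$, with constants $c_1,c_2>0$. Fix an integer $\ell\ge6c_2/c_1$. Given a large $N$, define $\eps$ by $N=6c_2\eps^{-4}$. Then $6n_\eps\le N\le\ell n_\eps$, so we can choose integers $6\le\ell_\nu\le\ell$ with $\sum\ell_\nu=N$.

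Next we choose the directions and sizes of the blow-ups. The endomorphism
\[
Q_\nu=\int\varphi_\nu\,[P]_{E_\nu}\,dx
\]
of $\Lambda^+\simeq\RR^3$ has eigenvalues in $[C^{-1},C]$. Let $v_1,\dots,v_6$ be unit vectors along the six axes through the vertices of an icosahedron. Then $\sum v_m\otimes v_m=2\,\mathrm{Id}$. The six tensors $v_m\otimes v_m$ form a basis of the symmetric matrices, since their Gram matrix has diagonal entries $1$ and off-diagonal entries $1/5$.

Let $J_{\nu m}$ be a complex structure in the direction of $Q_\nu^{1/2}v_m$, and let $a_{\nu m}=\frac12|Q_\nu^{1/2}v_m|^2$. If $\ell_\nu>6$, put $J_{\nu m}=J_{\nu6}$ for $m>6$, and divide the sixth weight equally among the indices $6,\dots,\ell_\nu$. Then
\begin{equation}\label{decomp}
Q_\nu=\sum_{m=1}^{\ell_\nu}a_{\nu m}\,e_{J_{\nu m}},\qquad C^{-1}\le a_{\nu m}\le C.
\end{equation}
Moreover $e_{J_{\nu1}},\dots,e_{J_{\nu6}}$ is a basis of $S_{E_\nu}$ whose dual basis is uniformly bounded.

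Write $i=(\nu,m)$. In the coordinates at $x_\nu$, put
\[
p_i=\Big(\frac m{4\ell},0,0,0\Big),\qquad r_i=|x-p_i|,\qquad r_0=\frac1{100\ell}.
\]
The balls $\{r_i\le3r_0\}$ are mutually disjoint. Let $\mu:\tilde M\to M$ be obtained by blowing up each $p_i$ with respect to $J_i$. Then $\tilde M=M\#N\CPb$. We omit $\mu^*$ from the notation, and put
\begin{gather*}
G_i=G_{J_i}(\,\cdot-p_i),\qquad G_i^K=G^K_{J_i}(\,\cdot-p_i),\qquad\zeta_i=\chi(r_i/r_0),\\
B_i=E_\nu+\eps^2a_iG_i,\qquad \hat g=g_\eps+\eps^2\sum_ia_i\zeta_iG_i .
\end{gather*}
Thus $B_i$ is a Burns metric whose exceptional sphere has size comparable to $\eps$, and $\hat g$ is a smooth metric on $\tilde M$.

Let $\rho=(\eps^2+r_i^2)^{1/2}$ on $\{r_i\le r_0\}$, and $\rho=(\eps^2+r_0^2)^{1/2}$ elsewhere. Then $\eps\le\rho\le1$. Let $D_x$ be the $\hat g$-ball of radius $c_0\rho(x)$ about $x$, where $c_0>0$ is a small fixed constant. After rescaling by $\rho(x)^{-1}$, these balls have uniformly bounded geometry. We say that $x$ is \emph{near $p_i$} if $r_i(x)\le r_0/2$. In that case $\zeta_i=1$ on $D_x$.

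We write $|\cdot|_x$ for the norm on $D_x$ at scale $\rho(x)$. It is the $C^{2,\alpha}$-norm for symmetric 2-tensors, and the $C^{0,\alpha}$-norm for endomorphisms of $\Lambda^2$. The blow-down of the Burns space has bounded derivatives at scale $\rho$. Hence $|u|_x$, for a tensor pulled back from $M$, is controlled by the Euclidean $C^{2,\alpha}$-norm of $u$ at scale $\rho$. We also have
\[
|G_i^K|_x\le C\rho^{-2}\ \text{ for $x$ near $p_i$},\qquad |G_i^K|_x\le C\ \text{ otherwise}.
\]
Finally, define
\[
\|h\|=\sup_x\rho^{1/2}|h|_x,\qquad\|F\|=\sup_x\rho^{5/2}|F|_x
\]
for symmetric 2-tensors $h$ and endomorphisms $F$ respectively.

\subsection{An approximate solution}
In view of \eqref{decomp}, Lemma \ref{lem:cell} applies to
\[
U_\nu=G^{K_0}*\big(\varphi_\nu[P]_{E_\nu}\big)-\sum_ma_{\nu m}G^{K_0}_{\nu m}.
\]
We put
\[
g_0=g_\eps-\eps^2\sum_\nu U_\nu .
\]
Near $p_i$, all terms of $\sum U_\nu$ other than $-a_iG_i$ come from smooth tensors on $M$ with derivatives bounded by $C_*$. Therefore
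\begin{equation}\label{close}
\begin{aligned}
|g_0-\hat g|_x&\le C_*\eps^2&&\text{for all $x$},\\
|g_0-B_i|_x&\le C_*\eps^2&&\text{for $x$ near $p_i$},\\
|g_0-E_\nu|_x&\le C\eps^2\rho^{-2}+C_*\eps^2&&\text{if $\rho(x)\ge2\eps$}.
\end{aligned}
\end{equation}
The last estimate holds for every $x_\nu$ within distance $C_*$ of $x$. In particular $g_0$ is a smooth metric on $\tilde M$.

The unknown is a pair $w=(h,b)$, where $h$ is a symmetric 2-tensor of class $C^{2,\alpha}$ and $b\in\RR^N$. We give it the norm $\|w\|=\|h\|+\max|b_i|$, and also write $w$ for the tensor $h+\sum b_i\zeta_iG_i$. Then $|\eps^2w|_x\le C\eps^2\rho^{-2}\|w\|\le C\|w\|$. So there is a fixed $\tau_0>0$ such that, for $\|w\|\le\tau_0$, we have $|b_i|\le a_i/2$ and
\[
g_w=g_0+\eps^2w
\]
is a metric close to $g_0$. Define
\[
\Phi(w)=\Big[\eps^{-2}A(g_w)-\frac f{12}\Pi_{g_w}\Big]_{g_0}.
\]
This is a smooth map into the space $\ms F$ of $C^{0,\alpha}$-sections of $S_{g_0}$. The equation $\Phi(w)=0$ says exactly that $\eps^2g_w$ is ASD with scalar curvature $f\circ\mu$.

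\begin{proposition}\label{prop:approx}
We have $\|\Phi(0)\|\le CK_0^{-1}+o(1)$.
\end{proposition}

\begin{proof}
Suppose first that $\rho(x)\le\eps^{1/2}$, so that $x$ is near some $p_i$. Since $A(B_i)=0$, \eqref{basic} and \eqref{close} give $|A(g_0)|_x\le C_*\eps^2\rho^{-2}$. Hence
\[
|\Phi(0)|_x\le C_*\rho^{-2}\le C_*\eps^{1/4}\rho^{-5/2}.
\]

Now suppose that $\rho(x)\ge\eps^{1/2}$. We have $|U_\nu|_x\le C_*\rho^{-2}$. Expand $A$ about $g_\eps$, and then replace $A'_{g_\eps}U_\nu$ by $A'_{E_\nu}U_\nu$. By \eqref{basic},
\[
\Big|\eps^{-2}A(g_0)-A(g)+\sum_\nu A'_{E_\nu}U_\nu\Big|_x\le C_*\eps^2\rho^{-6}\le C_*\eps^{1/4}\rho^{-5/2}.
\]
By Lemma \ref{lem:cell}, $A'_{E_\nu}U_\nu=\varphi_\nu[P]_{E_\nu}+Z_\nu$. At most $CK_0^4$ of the $Z_\nu$ are non-zero on $D_x$, and each has norm at most $CK_0^{-5}$. Thus
\[
\Big|\sum_\nu A'_{E_\nu}U_\nu-P\Big|_x\le CK_0^{-1}+C_*\eps^2 .
\]
Since $A(g)-P=\frac f{12}\Pi_g$ and $|\Pi_{g_0}-\Pi_g|_x\le C_*\eps$, the proposition follows.
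\end{proof}

The derivative of $\Phi$ is
\[
D\Phi(w)w'=\big[A'_{g_w}w'\big]_{g_0}-\frac{\eps^2f}{12}\big[\Pi'_{g_w}w'\big]_{g_0}.
\]
The second term has weighted norm at most $C\eps^2\|w'\|$. We include it in the $o(1)$ terms from now on.

\begin{lemma}\label{lem:nonlin}
Let $\|w\|\le\tau_0$. Then
\begin{enumerate}
\item[\em (i)] $|A'_{g_w}G_i|_x\le(C\|w\|+o(1))\,\rho^{-5/2}$ for $x$ near $p_i$,
\item[\em (ii)] $\|D\Phi(w)-D\Phi(0)\|\le C\|w\|+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), compare $g_w$ with the Burns metric $B=E_\nu+\eps^2(a_i+b_i)G_i$. We have $A'_BG_i=0$ by \eqref{exact}, and $|g_w-B|_x\le C_*\eps^2+\eps^2\rho^{-1/2}\|w\|$. So \eqref{basic} gives
\[
|A'_{g_w}G_i|_x\le\big(C_*\eps^2\rho^{-3/2}+C\eps^2\rho^{-2}\|w\|\big)\rho^{-5/2}.
\]
Since $\rho\ge\eps$, this proves (i).

For (ii), let $u$ be a tensor with $|u|_x\le C\rho^{-1/2}$. By \eqref{basic},
\[
|A'_{g_w}u-A'_{g_0}u|_x\le C\rho^{-2}|\eps^2w|_x|u|_x\le C\|w\|\rho^{-5/2}.
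\]
This covers the first component of $w'$. It also covers $\zeta_iG_i$ when $x$ is not near $p_i$. When $x$ is near $p_i$, apply (i) to $w$ and to $0$.
\end{proof}

\subsection{A local right inverse}
The following is the main step. It is essential that $C_1$ depends neither on the number of blow-ups nor on $K_0$.

\begin{proposition}\label{prop:inverse}
There is a constant $C_1=C_1(M,g,f)$ with the following property. For every $K_0$ and all sufficiently small $\eps$, there is a linear map $\ms R$ from $\ms F$ to the space of pairs $w$ such that
\[
\|\ms RF\|\le C_1\|F\|,\qquad\|D\Phi(0)\ms RF-F\|\le\tfrac14\|F\|.
\]
\end{proposition}

\begin{proof}
It suffices to define $\ms R$ on smooth sections and extend it by continuity. Let $\|F\|\le1$ and $R\ge16$. Split $F$ into inner parts and an outer part:
\[
F_i=\chi\Big(\frac{r_i}{R\eps}\Big)F,\qquad F^o=F-\sum_iF_i .
\]
Their norms are at most $C$.

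\emph{The inner parts.} Apply Proposition \ref{prop:inner} after dilating the coordinates at $p_i$ by $\eps^{-1}$. The section $F_i$ has size at most $C\eps^{-5/2}$. So we obtain $u_i$ with
\[
A'_{B_i}u_i=[F_i]_{B_i},\qquad|u_i|_x\le C(R)\,\eps^{1/2}\rho^{-1}\quad(r_i\le3r_0).
\]
Put $h^{in}=\sum\zeta_iu_i$. Then $\|h^{in}\|\le C(R)$. For $x$ near $p_i$, \eqref{basic} and \eqref{close} give $|A'_{g_0}u_i-F_i|_x\le C_*\eps^2\rho^{-5/2}$. If $x$ is near no $p_i$, then all $F_i$ vanish on $D_x$, and $|h^{in}|_x\le C(R)\eps^{1/2}$. Hence
\begin{equation}\label{innererr}
\Big\|A'_{g_0}h^{in}-\sum_iF_i\Big\|=o(1).
\end{equation}

\emph{The outer part.} The section $F^o$ vanishes on each $\{r_i\le R\eps\}$. So $F^o_\nu=\varphi_\nu[F^o]_{E_\nu}$ is a smooth function on the chart at $x_\nu$. Its $L^1$-norm is at most $C$, because $r^{-5/2}$ is locally integrable on $\RR^4$. Define $c_{\nu m}$ by
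\[
\sum_{m=1}^6c_{\nu m}\,e_{J_{\nu m}}=\int F^o_\nu\,dx,\qquad c_{\nu m}=0\quad(m>6).
\]
Then $|c_{\nu m}|\le C$. Put
\[
V_\nu=G^K*F^o_\nu-\sum_mc_{\nu m}G^K_{\nu m}.
\]
The tensor $\sum V_\nu$ is represented by the pair $w^o=(h^o,b)$, where
\[
b_i=-c_i,\qquad h^o=\sum_\nu G^K*F^o_\nu-\sum_ic_i\,(G_i^K-\zeta_iG_i).
\]

Put $\rho_R=\max(\rho,R\eps)$. We claim that
\begin{equation}\label{conv}
|G^K*F^o_\nu|_x\le C\rho_R^{-1/2},\qquad|h^o|_x\le C(K)\,\rho_R^{-1/2}.
\end{equation}
Indeed, the $C^{0,\alpha}$-norm of $F^o_\nu$ at scale $\rho_R$ is at most $C\rho_R^{-5/2}$. Use a cut-off function to separate the part of $F^o_\nu$ in a ball about $\mu(x)$ whose radius is a small multiple of $\rho_R(x)$. For this part, use the Schauder estimate for convolution with a kernel that is homogeneous of degree $-2$ and smooth off the origin. For the remaining part, differentiate under the integral sign and use
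\[
\int_{\substack{|y|\le L\\ |y-\mu(x)|\ge C^{-1}\rho_R(x)}}|y-\mu(x)|^{-2-j}\rho_R(y)^{-5/2}\,dy\le C\rho_R(x)^{-1/2-j},\qquad0\le j\le3.
\]
To check this inequality, let $p_i$ be the blown-up point closest to $\mu(x)$. The region $|y-p_i|\le C\rho_R(x)$ contributes at most $C\rho_R(x)^{-2-j}\rho_R(x)^{3/2}$. In the rest of the neighbourhood of $p_i$, the integrand is at most $C|y-p_i|^{-9/2-j}$, which gives the same bound. The other points are bounded in number and lie at a definite distance, so they contribute at most $C$.

This proves the first estimate in \eqref{conv}, even at the larger scale $\rho_R$. The second follows, since at most $CK^4$ terms are non-zero on $D_x$, and each $G_i^K-\zeta_iG_i$ is a smooth tensor on $M$ with bounded derivatives. In particular $\|w^o\|\le C(K)$.

We now estimate $A'_{g_0}w^o-F^o$. Suppose first that $\rho(x)\le R^{1/2}\eps$. Then $x$ is near some $p_i$, and $F^o=0$ on $D_x$. By \eqref{basic} and \eqref{conv},
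\[
|A'_{g_0}h^o|_x\le C(K)\,\rho^{-2}(R\eps)^{-1/2}\le C(K)\,R^{-1/4}\rho^{-5/2}.
\]
The term $b_iG_i$ contributes $o(1)\rho^{-5/2}$, by Lemma \ref{lem:nonlin}(i).

Suppose next that $\rho(x)\ge R^{1/2}\eps$. Then $|g_0-E_\nu|_x\le CR^{-1}+o(1)$ by \eqref{close}. We replace $A'_{g_0}$ by $A'_{E_\nu}$ on each term of $V_\nu$. The terms $G^K*F^o_\nu$, and the terms $G_i^K$ for which $x$ is not near $p_i$, have norm at most $C\rho^{-1/2}$. For them \eqref{basic} bounds the error by $(CR^{-1}+o(1))\rho^{-5/2}$. If $x$ is near $p_i$, then $A'_{E_\nu}G_i^K=0$ on $D_x$, while $|A'_{g_0}G_i^K|_x=o(1)\rho^{-5/2}$ by Lemma \ref{lem:nonlin}(i). Therefore
\[
\Big|A'_{g_0}w^o-\sum_\nu A'_{E_\nu}V_\nu\Big|_x\le\big(C(K)R^{-1}+o(1)\big)\rho^{-5/2}.
\]
By Lemma \ref{lem:cell}, $A'_{E_\nu}V_\nu=F^o_\nu+Z_\nu$. As before, $|\sum Z_\nu|_x\le CK^4K^{-5}$. Finally, $|\sum F^o_\nu-F^o|_x\le(CR^{-1}+o(1))\rho^{-5/2}$.

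\emph{Conclusion.} Put $\ms RF=(h^{in}+h^o,b)$. The two cases above and \eqref{innererr} give
\[
\|D\Phi(0)\ms RF-F\|\le CK^{-1}+C(K)R^{-1/4}+o(1).
\]
Choose $K$, and then $R$, so that each of the first two terms is at most $1/12$. These choices depend only on $(M,g,f)$, and so does the bound $C_1=C(K)+C(R)$ for $\ms R$.
\end{proof}

\subsection{Solution of the equation}
We can now put the three estimates together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the map $T(F)=F-\Phi(\ms RF)$ on the ball $\|F\|\le t$ in $\ms F$, where $C_1t\le\tau_0$. By Proposition \ref{prop:inverse} and Lemma \ref{lem:nonlin}(ii),
\[
\|DT\|\le\tfrac14+CC_1^2t+o(1).
\]
Fix $t$ with $CC_1^2t\le1/8$. Next use Proposition \ref{prop:approx} to fix $K_0$ so that $\|\Phi(0)\|\le t/2$ for all small $\eps$. For small $\eps$, that is, for all large $N$, we have $\|DT\|\le1/2$. So $T$ is a contraction of the ball, and its fixed point $F$ gives a solution $w=\ms RF$ of $\Phi(w)=0$. Moreover $D\Phi(w)\ms R=\mathrm{Id}-DT$ is invertible, so $D\Phi(w)$ is surjective.

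The metric $g'=g_w$ is so far only of class $C^{2,\alpha}$. We replace it by a nearby smooth solution, keeping $\eps$ fixed. Let $\Theta$ denote $\Phi$ regarded as a function of the metric. Then $\Theta(g')=0$, and $D\Theta(g')$ is surjective and has surjective symbol. Choose a smooth metric $g_1$ close to $g'$, and let $D_1^*$ be the formal adjoint of $D\Theta(g_1)$. The operator $D\Theta(g')D_1^*:C^{4,\alpha}\to C^{0,\alpha}$ is elliptic, so its image is closed and of finite codimension. Smooth tensors are dense, so there is a finite-dimensional space $V$ of smooth tensors for which
\[
C^{4,\alpha}\oplus V\ni(\psi,v)\longmapsto D\Theta(g')(D_1^*\psi+v)
\]
is surjective. By the implicit function theorem, for every smooth metric $g_2$ sufficiently close to $g'$ there is a small pair $(\psi,v)$ with
\[
\Theta(g_2+D_1^*\psi+v)=0.
\]
This is a fourth order elliptic system for $\psi$ with smooth coefficients, so $\psi$ is smooth. We have thus found smooth solutions $g''$ arbitrarily close to $g'$ in $C^{2,\alpha}$. Put $\tilde g=\eps^2g''$. This proves (i).

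Surjectivity is an open condition, so $D\Theta(g'')$ is surjective. The tensor inside the bracket defining $\Theta$ vanishes at $g''$. Hence $D\Theta(g'')$ is the linearization of the pair $(W^+,s)$, followed by a bundle isomorphism. This proves (ii).

For (iii), put $g^\sharp=g_\eps+\eps^2\sum(a_i+b_i)\zeta_iG_i$. Since $|b_i|\le a_i/2$ and $G_i\ge0$, we have $g^\sharp\ge g_\eps$ and $g^\sharp\ge\hat g/2$. Also $|g'-g^\sharp|_x\le C_*\eps^2+C\eps^{3/2}$. So we may assume that
\[
(1-o(1))\,g^\sharp\le g''\le(1+o(1))\,g^\sharp ,
\]
which gives the lower bound for $\tilde g$.

Outside the regions $\{r_i\le\eps^{1/2}\}$ we have $g^\sharp\le(1+C\eps)g_\eps$. Each of these regions has $g''$-volume $O(\eps^2)$ and diameter $O(\eps^{1/2})$. Their total $\tilde g$-volume is therefore $O(N\eps^6)=O(\eps^2)$. A minimizing $g_\eps$-geodesic of length $d$ meets at most $C(1+d)$ of the regions. Going around them increases its length by at most $C\eps^{1/2}(1+d)$. After rescaling by $\eps$, we obtain the assertion on distances.
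\end{proof}

\section{Metrics of positive type and ALE metrics}\label{s:pos}
It remains to derive the two criteria stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Assume (i), and let $g$ be a metric with $A(g)>0$. For a small constant $\kappa>0$, each of the functions $f=\kappa,0,-\kappa$ satisfies \eqref{hyp}. Theorem \ref{thm:main} gives unobstructed ASD metrics with these three scalar curvatures for all large $N$. Rescaling them gives (iii). Clearly (iii) implies (ii). An ASD metric with $s>0$ has $A=s/12>0$, so (ii) implies (i).

For the last assertion, take $M=\CP^2$ with the Fubini--Study metric and the complex orientation. By \eqref{Kahler} it has $A\ge0$. Hence $W^++cs=A+(c-\frac1{12})s>0$ for every $c>1/12$. On the other hand, $b^+(M\#N\CPb)=1$ for every $N$. On an ASD manifold the Hodge Laplacian on $\Lambda^+$ is $\nabla^*\nabla+s/3$, so positive type implies $b^+=0$. Thus (ii) fails for this $M$.
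\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ALE}]
By Theorem \ref{thm:crit}, the hypothesis gives an ASD metric $\tilde g$ of positive scalar curvature on $M\#N\CPb$ for all large $N$. The conformal Laplacian $-6\Delta+s$ then has a positive Green function $u$ with pole at $\infty$. The metric $u^2\tilde g$ on $X\#N\CPb$ is scalar-flat and ASD. It is ALE by the standard expansion of $u$ in a uniformizing chart \cite{LP87,V10}.

Conversely, write the given ALE metric as $u^2\tilde g$, where $\tilde g$ is a smooth orbifold metric on the compactification. Then $u$ is a positive solution of $(-6\Delta+s)u=0$ away from $\infty$, and it is unbounded near $\infty$. Hence $(-6\Delta+s)u=c\,\delta_\infty$ with $c>0$. Pairing this equation with a positive first eigenfunction $\phi$ of $-6\Delta+s$ shows that the first eigenvalue is positive. So $\phi^2\tilde g$ is ASD with positive scalar curvature, and it satisfies $A>0$.
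\end{proof}

\begin{remark}{\em
The inequality $A>0$ can be tested on a conformal class. Let $\lambda$ be the smallest eigenvalue of $W^+$, regarded as a function on $M$. The class contains a metric with $A>0$ if and only if the first eigenvalue of $-6\Delta+s+12\lambda$ is positive. Indeed, under $g\mapsto u^2g$ the function $s+12\lambda$ becomes
\[
u^{-3}\big(-6\Delta u+(s+12\lambda)u\big).
\]
If this is positive for some $u>0$, the first eigenvalue is positive. Conversely, choose a smooth function $q<12\lambda$ so close to $12\lambda$ that $-6\Delta+s+q$ is still positive, and take for $u$ its first eigenfunction.
}\end{remark}

\begin{remark}{\em
Let $\Gamma$ be a finite group of orientation-preserving isometries of a manifold $(M,g)$, and let $f$ be $\Gamma$-invariant. Applying Theorem \ref{thm:main} to the orbifold $M/\Gamma$ gives $\Gamma$-invariant ASD metrics with scalar curvature $f\circ\mu$ on $M\#N\CPb$, for all large multiples $N$ of the order of $\Gamma$.
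}\end{remark}

\begin{remark}{\em
The condition $A>0$ is necessary in the sense of Theorem \ref{thm:crit}, that is, on some blow-up of $M$. We do not claim that every smooth Gromov--Hausdorff limit of ASD metrics of non-negative scalar curvature satisfies $A\ge0$. We have also not tried to estimate the smallest possible $N$.
}\end{remark}

\end{document}
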